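\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\CV}{\mathcal V}
\newcommand{\CE}{\mathcal E}
\newcommand{\CT}{\mathcal T}
\newcommand{\CL}{\mathcal L}
\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\mfb}{\mathfrak b}
\newcommand{\mfn}{\mathfrak n}
\newcommand{\mfm}{\mathfrak m}
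\newcommand{\rD}{\mathrm D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gB}{g_{\mathrm{BPHZ}}}

\begin{document}

\title{The Polchinski flow and Connes--Kreimer renormalisation:\\ arbitrary potentials, continuum limit and Lipatov asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bruned, Laubie and Minguella showed that, for polynomial potentials and with an ultraviolet cutoff, the Connes--Kreimer series of renormalised Feynman diagrams formally solves the Polchinski equation. We extend this to all smooth local potentials, prove the formula they proposed for the renormalised potential in that case, and remove the cutoff for any power counting. We then determine the large-order behaviour of the solution on the torus in the full subcritical regime. For a potential of degree $p$, the coefficients of even order $n$ equal $A^n(n!)^{p/2-1}e^{O(\sqrt n)}$, where $A$ is given by the instanton. For even potentials, the coefficients of the free energy have an exact equivalent $cA^n(n!)^{p/2-1}n^b(\log n)^m$.
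\end{abstract}

\tableofcontents

\section{Introduction}

This work concerns two approaches to the perturbative renormalisation of Euclidean quantum fields, the flow equation of Polchinski \cite{P84} and the algebraic method of Connes and Kreimer \cite{CK}. We ask in what generality they give the same series, and how this series behaves. A theory on the torus $\Lambda=(\R/\Z)^d$ is a formal measure on fields $\phi\colon\Lambda\to\R^N$,
\[
e^{\alpha V[\phi]}\dd\gamma_G(\phi),\qquad V[\phi]=\int_\Lambda F\big(x,\phi(x),\dots,\nabla^q\phi(x)\big)\dd x .
\]
Here $\gamma_G$ is Gaussian with a covariance $G$ of order $-\sigma$, for instance $(m^2-\Delta)^{-\sigma/2}$. The choice $F=-|\phi|^4$ gives the $\phi^4$ and $O(N)$ models. The sine-Gordon model $F=\cos\beta\phi$ and the sigma models $F=-h_{ij}(\phi)\nabla\phi_i\cdot\nabla\phi_j$ are not polynomial.

In the first approach, one regularises $G$ at a scale $\eps$, interpolates between $G_0=G$ and $G_\infty=0$, and solves the Polchinski equation
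\begin{equation}\label{eq:pol}
\partial_\lambda V_\lambda+\frac\hbar2\mathrm{Tr}(\dot G_\lambda\rD^2V_\lambda)+\frac12\rD V_\lambda\,\dot G_\lambda\,\rD V_\lambda=0 .
\end{equation}
The potential $V_0$ is required to be local, and its counterterms are fixed by the BPHZ conditions at $\lambda=\infty$. In the second approach, one writes down at once a sum over connected diagrams,
\begin{equation}\label{eq:ansatz}
V_\lambda[\phi]=\sum_\Gamma\frac{\alpha^{|\CV|}\hbar^{L(\Gamma)}}{S(\Gamma)}(\hat\Pi_\lambda\Gamma)[\phi],\qquad \hat\Pi_\lambda=(g\otimes\Pi_\lambda)\Delta .
\end{equation}
The diagram $\Gamma$ has vertex set $\CV$, edge set $\CE$, loop number $L(\Gamma)$ and symmetry factor $S(\Gamma)$. The coproduct $\Delta$ extracts divergent subdiagrams, and the character $g$ replaces them by counterterms.

Bruned, Laubie and Minguella \cite[Theorem 1.1]{BLM} proved that \eqref{eq:ansatz} formally solves \eqref{eq:pol} when $F$ is a polynomial and $\eps>0$. For general $F$ they suggested a formula for $V_0$, but left open even the definition of $\hat\Pi_\lambda$. They obtained estimates uniform in $\eps$ for the subcritical $\phi^4$ model, with constants that depend on the order in an unspecified way.

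\subsection{Main results}

The notation is defined in Section~\ref{sec:setting}. We begin with the equivalence itself.

\begin{theorem}\label{thm:equiv}
Let $F$ be any smooth function and $\eps>0$. For every character $g$, the series \eqref{eq:ansatz} is the unique formal solution of \eqref{eq:pol} with its value at $\lambda=0$. The diagrammatic form \eqref{eq:flow} of the equation has exactly one solution satisfying the BPHZ boundary conditions, and this solution gives \eqref{eq:ansatz} with $g=\gB$.
\end{theorem}

This yields the formula suggested at the end of \cite[Section 2]{BLM}, in which $\Upsilon_v$ is the derivative of $F$ attached to the vertex $v$.

\begin{corollary}\label{cor:V0}
For every smooth $F$, the renormalised potential is
\[
V_0[\phi]=\alpha V[\phi]+\sum_{\substack{\deg\Gamma+|\mfn|\le0\\ \CE\ne\emptyset}}\alpha^{|\CV|}\hbar^{L(\Gamma)}\frac{\gB(\Gamma,\mfn)}{S(\Gamma)\,\mfn!}\int_\Lambda\prod_{v\in\CV}\partial^{\mfn(v)}\Upsilon_v[\phi](x)\dd x .
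\]
\end{corollary}

From now on $g=\gB$. The next statement makes no renormalisability assumption.

\begin{theorem}\label{thm:limit}
Let $F$ be smooth. For $\lambda\in(0,\infty]$, every term of \eqref{eq:ansatz} converges as $\eps\to0$, and the limiting series solves \eqref{eq:pol} on $(0,\infty)$. If the scale decomposition is regular (Definition~\ref{def:regular}), then uniformly in $\lambda\le1$ and small $\eps$,
\[
|(\hat\Pi_\lambda\Gamma)[\phi]|\lesssim\lambda^{\deg\Gamma}(1+|\log\lambda|)^{|\CE|}.
\]
\end{theorem}

The same proof covers the minimal subtraction schemes used by Costello, see Corollary~\ref{cor:schemes}.

Our main result gives the size of this solution. We call the theory \emph{subcritical} if $F$ is a polynomial of degree $p\ge3$ independent of $x$, if $2q\le\sigma$, and if each monomial $\partial^{k_1}\phi_{i_1}\cdots\partial^{k_j}\phi_{i_j}$ of $F$ satisfies
\begin{equation}\label{eq:subcrit}
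\sum_{l=1}^j\Big(\frac{d-\sigma}2+|k_l|\Big)_+<d .
\end{equation}
For the $\phi^4$ and $O(N)$ models this is the whole range $\sigma>d/2$. The class also contains $P(\phi)_2$, and derivative couplings of Yang--Mills type in dimension three.

Fix $\lambda\in(0,\infty]$, set $\eps=0$ and $\hbar=1$, and write $V_\lambda[\phi]=\sum_{n\ge1}\alpha^nV^{(n)}[\phi]$. Assume that $C=G-G_\lambda$ is positive semidefinite, with Cameron--Martin space $H$. Let $Q$ be the homogeneous part of degree $p$ of $V$, and assume that it does not vanish identically on $H$. The \emph{instantons} are the maximisers on $H$ of
\[
I(\varphi)=\log|Q[\varphi]|-\tfrac12|\varphi|_H^2 .
\]
By homogeneity, they are the fields that attain
\[
A=\max\big\{|Q[\varphi]|:\ |\varphi|_H^2=p\big\}.
\]

\begin{theorem}\label{thm:lipatov}
Consider a subcritical theory as above. Let $n\to\infty$ along the even integers, or along all integers if $Q\ge0$ on $H$.
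\begin{enumerate}
\item[(i)] For every smooth $\phi$,
\[
V^{(n)}[\phi]=A^n\,(n!)^{p/2-1}\,e^{O(\sqrt n)} .
\]
The corresponding upper bound on $|V^{(n)}[\phi]|$ holds for all $n$.
\item[(ii)] If $F$ has no monomial of degree $p-1$, there are $c>0$, $b\in\mathbb Q$ and $m\in\N$ such that
\[
V^{(n)}[0]\sim c\,A^n\,(n!)^{p/2-1}\,n^b(\log n)^m .
\]
\item[(iii)] If moreover the instantons form a manifold of dimension $z$ whose tangent spaces are the kernels of $\rD^2I$, then $m=0$ and $b=z/2-p/4$.
\end{enumerate}
\end{theorem}

The case $Q\le0$ follows by changing $\alpha$ into $-\alpha$. For example, the free energy of the $\phi^4$ model with any $\sigma>d/2$ satisfies
\[
V^{(n)}[0]\sim c\,(-A)^n\,n!\,n^b(\log n)^m,\qquad A=16\sup_{\varphi\ne0}\frac{\|\varphi\|_{L^4}^4}{|\varphi|_H^4},
\]
and its Borel transform has radius of convergence exactly $1/A$. In general, (i) shows that \eqref{eq:ansatz} diverges for every $\alpha\ne0$ and every $\phi$. The word ``formal'' therefore cannot be removed from the theorem of \cite{BLM}.

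We do not compute the constant $c$, which should be a renormalised determinant, and we do not prove Borel summability. Theorem~\ref{thm:lipatov} is a finite-volume statement. It excludes critical theories, where renormalons are expected to change the rate \cite{DFR}.

\subsection{Literature}

That the subtraction of subdivergences amounts to local counterterms goes back to Bogoliubov and Parasiuk \cite{BP}. Krajewski and Martinetti \cite{KM} solved the Polchinski equation with a Hopf algebra of ordered diagrams. Theorem~\ref{thm:equiv} is in this tradition and uses labelled diagrams as in \cite{BLM}. The observation that makes it short is that counterterms should be viewed as distributions in the positions of the vertices.

The convergence of each diagram in Theorem~\ref{thm:limit} is a form of the BPHZ theorem, see Hairer \cite{Hairer}, and we do not claim it as new. We prove it by Polchinski's induction \cite{P84}, in position space as in \cite{Duch,BLM}, because we need the scaling in $\lambda$ and constants that do not depend on the size of the diagram. Exponential bounds on $\phi^4$ diagrams below dimension four are due to Rivasseau and Speer \cite{RS}. See \cite{FMRS,Kopper} for renormalisable theories, and Meyer \cite{Meyer} for a recent order-by-order analysis of the sine-Gordon flow.

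The asymptotics in Theorem~\ref{thm:lipatov} were predicted by Bender and Wu \cite{BW} for the anharmonic oscillator and by Lipatov \cite{Lip} for field theories. The oscillator was treated rigorously by Harrell and Simon \cite{HS}. For fields, the exponential rate was established by Spencer \cite{Spencer} on the lattice, by Breen \cite{Breen} for $\phi^4_2$, and by Magnen and Rivasseau \cite{MR} for $\phi^4_3$. The last work is the closest to ours, and the strategy of combining bounds on small scales with a semiclassical analysis is already there.

To our knowledge, the rate was not known in the full subcritical regime, and an asymptotic equivalent was not known even for $\phi^4_2$ or $\phi^4_3$. Our gain comes from an exact reduction. We run the flow up to a small but \emph{fixed} scale, after which the $n$-th coefficient is a finite-dimensional Laplace integral with an analytic phase.

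\section{Setting}\label{sec:setting}

\subsection{Fields and scale decompositions}

Fields are smooth maps $\phi\colon\Lambda\to\R^N$. An \emph{index} is a pair $\mfa=(i,k)$ with $1\le i\le N$, $k\in\N^d$ and $|k|\le q$. We set
\[
\phi_\mfa=\partial^k\phi_i,\qquad |\mfa|=|k|,\qquad [\mfa]=\frac{d-\sigma}2+|k|,
\]
and view $F$ as a function of $x$ and of the variables $\phi_\mfa$. A \emph{kernel} is a real matrix-valued distribution on $\Lambda$ with $C(-x)=C(x)^{\mathsf T}$. For $\mfa=(i,k)$ and $\mfb=(j,l)$ we write $C_{\mfa\mfb}(x-y)=\partial_x^k\partial_y^lC_{ij}(x-y)$. For a smooth kernel $R$ we write $\CL_R=\mathrm{Tr}(R\,\rD^2)$.

We are given $\sigma>0$ and kernels $G^\eps$, $\eps\in[0,1]$, which are smooth for $\eps>0$. We assume that their Fourier coefficients extend to functions on $\R^d$ that converge pointwise as $\eps\to0$ to the one for $\eps=0$, and satisfy
\begin{equation}\label{eq:symbol}
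|\partial^k\hat G^\eps(\xi)|\lesssim_k(1+|\xi|)^{-\sigma-|k|}
\end{equation}
uniformly in $\eps$. This covers mollifications of $(m^2-\Delta)^{-\sigma/2}$ with $m>0$ and, by a dyadic decomposition, of the propagators considered in \cite{BLM}.

A \emph{scale decomposition} is a family of smooth kernels $G^\eps_\lambda$, $\lambda\in(0,\infty]$, with $G^\eps_\infty=0$. As a map into $C^\infty$, it is continuous in $\lambda$ and of class $C^1$ on $(0,\infty)$. We require that $G^\eps_\lambda\to G^\eps=:G_0^\eps$ as $\lambda\to0$ when $\eps>0$, and that $G^\eps_\lambda\to G^0_\lambda$ as $\eps\to0$ when $\lambda>0$, both in $C^\infty$. We often omit $\eps$.

A formal solution of \eqref{eq:pol} is a series in $\alpha$ and $\hbar$ with no term of order $\alpha^0$, whose coefficients are smooth functionals of $\phi$, continuous in $\lambda$. With the signs in \eqref{eq:pol}, the function $e^{V_\lambda/\hbar}$ solves a heat equation, so the interaction in the usual sense is $-V$.

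\subsection{Diagrams and their renormalisation}

\begin{definition}
A \emph{forest} $\Gamma=(\CV,\CE)$ is a finite unoriented multigraph, with self-loops allowed, in which each half-edge $h$ carries an index $\mfa(h)$. A \emph{diagram} is a connected forest. We write $S(\Gamma)$ for the number of automorphisms, acting on vertices and half-edges. For a diagram we set
\[
L(\Gamma)=|\CE|-|\CV|+1,\qquad \deg\Gamma=d(|\CV|-1)-\sum_h[\mfa(h)],
\]
and call it a \emph{tree} if $L(\Gamma)=0$. The notation $\bar\Gamma\subset\Gamma$ means that $\bar\Gamma$ has all the vertices of $\Gamma$ and a subset of its edges.
\end{definition}

If the edge $e$ joins $v$ and $w$ and carries the indices $\mfa$ and $\mfb$ there, we put $C_e=C_{\mfa\mfb}(x_v-x_w)$. The \emph{elementary differential} of $\Gamma$ is the function on $\Lambda^\CV$ given by
\[
\Upsilon[\Gamma][\phi]=\prod_{v\in\CV}\Upsilon_v[\phi](x_v),\qquad \Upsilon_v[\phi]=\Big(\prod_{h\text{ at }v}\frac{\partial}{\partial\phi_{\mfa(h)}}\Big)F\big(\cdot,(\phi_\mfa)_\mfa\big).
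\]

A \emph{weight} $u$ assigns to each forest a distribution $u(\Gamma)$ on $\Lambda^\CV$, invariant under simultaneous translation of all the points. We require $u$ to be compatible with isomorphisms, to send disjoint unions to tensor products, and to equal $1$ on the vertex without edges. For a smooth kernel $R$ we define a new weight by
\[
(u\star R)(\Gamma)=\sum_{\bar\Gamma\subset\Gamma}u(\bar\Gamma)\prod_{e\notin\bar\Gamma}R_e .
\]

For $\mfn\colon\CV\to\N^d$, let $\delta^\mfn(f)=\int_\Lambda(\partial^\mfn f)(x,\dots,x)\dd x$. A distribution is \emph{local of order $\omega$} if it is a linear combination of the $\delta^\mfn$ with $|\mfn|\le\omega$. For $\omega<0$ this means that it vanishes. Fix a smooth map $X\colon\Lambda\to\R^d$ with $X(x)=x$ near $0$, and set $X_v^\mfn=\prod_{w\ne v}X(x_w-x_v)^{\mfn(w)}$. By integration by parts, the $\delta^\mfn$ with $\mfn(v)=0$ form a basis of the local distributions, and the $X_v^\mfn/\mfn!$ form the dual basis. Hence
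\begin{equation}\label{eq:T}
\CT_\Gamma U=\frac1{|\CV|}\sum_{v\in\CV}\ \sum_{\substack{\mfn(v)=0\\|\mfn|\le-\deg\Gamma}}\frac{U(X_v^\mfn)}{\mfn!}\,\delta^\mfn
\end{equation}
is a projection onto the local distributions of order $-\deg\Gamma$. It commutes with isomorphisms.

\begin{definition}
A \emph{character} is a weight $g$ such that $g(\Gamma)$ is local of order $-\deg\Gamma$ for every diagram $\Gamma$. Having chosen a base point $v$ in each diagram, we call $g(\Gamma,\mfn)=g(\Gamma)(X_v^\mfn)$, for $\mfn(v)=0$, its renormalisation constants. We set
\begin{equation}\label{eq:hatu}
\hat u_\lambda=g\star(G-G_\lambda),\qquad(\hat\Pi_\lambda\Gamma)[\phi]=\hat u_\lambda(\Gamma)\big(\Upsilon[\Gamma][\phi]\big).
\end{equation}
\end{definition}

This is the Connes--Kreimer formula. Indeed, $g(\bar\Gamma)$ contracts each component of $\bar\Gamma$ to a point. Leibniz' rule, in the form $\partial^\mfn/\mfn!=\sum_{\pi\ell=\mfn}\partial^\ell/\ell!$, then distributes its derivatives over the adjacent half-edges and the factors $\Upsilon_v$, where $\pi\ell(v)$ is the total order at $v$. Thus
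\[
\hat\Pi_\lambda\Gamma=\sum_{\bar\Gamma\subset\Gamma}\sum_\ell\frac1{\ell!}\,g(\bar\Gamma,\pi\ell)\,\Pi_\lambda\big(\Gamma/(\bar\Gamma,\ell)\big)=(g\otimes\Pi_\lambda)\Delta\Gamma ,
\]
where $\Pi_\lambda$ is the bare amplitude with propagator $G-G_\lambda$. For polynomial $F$, expanding $\Upsilon$ into monomials attaches legs to the vertices and produces the coefficients of the ansatz in \cite{BLM}.

\begin{remark}
Three conventions differ from \cite{BLM}. Our edges are unoriented. The monomials on the torus are made periodic through $X$. Finally, we allow part of a multiple edge to be extracted, which is needed because the flow can join two legs of a counterterm into a loop.
\end{remark}

The diagrammatic form of the Polchinski equation is the following system for a family of weights:
\begin{equation}\label{eq:flow}
\partial_\lambda u_\lambda(\Gamma)=-\sum_{e\in\CE}(\dot G_\lambda)_e\,u_\lambda(\Gamma\setminus e).
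\end{equation}
The \emph{BPHZ boundary conditions} ask that $u_0$ be a character and that $\CT_\Gamma u_\infty(\Gamma)=0$ for every diagram with at least one edge. The character $\gB$ is defined on such diagrams by Bogoliubov's recursion
\begin{equation}\label{eq:bogo}
\gB(\Gamma)=-\CT_\Gamma\sum_{\bar\Gamma\subsetneq\Gamma}\gB(\bar\Gamma)\prod_{e\notin\bar\Gamma}G_e .
\end{equation}

\section{Proof of the equivalence}

For a weight $u$, let $V^u$ be the series \eqref{eq:ansatz} with $u(\Gamma)(\Upsilon[\Gamma])$ in place of $\hat\Pi_\lambda\Gamma$, and let $Z^u=\exp(V^u/\hbar)$.

\begin{lemma}\label{lem:star}
Let $R,R'$ be smooth kernels and $R_t$ a $C^1$ family of smooth kernels. Then $(u\star R)\star R'=u\star(R+R')$, and $u_t=u\star R_t$ satisfies
\begin{equation}\label{eq:star}
\partial_tu_t(\Gamma)=\sum_e(\dot R_t)_e\,u_t(\Gamma\setminus e),\qquad \partial_tZ^{u_t}=\frac\hbar2\CL_{\dot R_t}Z^{u_t}.
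\end{equation}
In particular, $Z^{u\star R}=\exp(\frac\hbar2\CL_R)Z^u$.
\end{lemma}

\begin{proof}
The first two identities follow by expanding and by differentiating the product over the edges.

For the third, note that $j$ copies of the same diagram have $j!$ automorphisms besides those of each copy. Hence $Z^u$ is the sum over all forests of $\alpha^{|\CV|}\hbar^{|\CE|-|\CV|}u(\Gamma)(\Upsilon[\Gamma])/S(\Gamma)$. Let $\mathcal G(n,E)$ be the set of forests on $\{1,\dots,n\}$ with $E$ numbered and oriented edges. By the orbit-stabiliser theorem,
\begin{equation}\label{eq:labelled}
Z^u=\sum_{n,E}\frac{\alpha^n\hbar^{E-n}}{n!\,E!\,2^E}\sum_{\Gamma\in\mathcal G(n,E)}u(\Gamma)(\Upsilon[\Gamma]).
\end{equation}
Differentiate this for $u=u_t$. By symmetry, the sum over $e$ may be replaced by $E$ times the contribution of the last edge. An element of $\mathcal G(n,E)$ consists of some $\Gamma'\in\mathcal G(n,E-1)$ and two arbitrary pairs $(v,\mfa)$, $(w,\mfb)$ describing the last edge. The chain rule gives
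\[
\sum_{v,\mfa,w,\mfb}(\dot R_t)_{\mfa\mfb}(x_v-x_w)\,\Upsilon[\Gamma]=\CL_{\dot R_t}\Upsilon[\Gamma'].
\]
Since $E/(E!\,2^E)=\frac12/((E-1)!\,2^{E-1})$, the third identity follows. The last claim is the case $R_t=tR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv} and Corollary~\ref{cor:V0}]
Apply Lemma~\ref{lem:star} with $u=g$ and $R_\lambda=G-G_\lambda$. The two equations in \eqref{eq:star} become \eqref{eq:flow} and, after division by $Z^{\hat u_\lambda}$, equation \eqref{eq:pol}. The latter expresses the $\lambda$-derivative of the coefficient of $\alpha^n\hbar^L$ through coefficients that come before $(n,L)$ in the lexicographic order. A formal solution is therefore determined by its initial value.

In the same way, induction on the number of edges shows that any solution of \eqref{eq:flow} equals $u_0\star(G-G_\lambda)$. If $u_0$ is a character, then $\CT_\Gamma u_0(\Gamma)=u_0(\Gamma)$. The condition $\CT_\Gamma u_\infty(\Gamma)=0$ is then exactly \eqref{eq:bogo}, which has one solution.

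Finally, $\hat u_0(\Gamma)=\gB(\Gamma)=\sum_\mfn\gB(\Gamma,\mfn)\delta^\mfn/\mfn!$. Testing against $\Upsilon[\Gamma]$ gives the corollary.
\end{proof}

\section{Removing the cutoff with the flow}\label{sec:analytic}

\begin{definition}\label{def:regular}
Let $C^\eps_\mu$, $\mu,\eps\in(0,1]$, be smooth kernels of class $C^1$ in $\mu$ that tend to $0$ in $C^\infty$ as $\mu\to0$. The family is \emph{regular} if $G^\eps-C^\eps_1$ and each $\dot C^\eps_\mu$ converge in $C^\infty$ as $\eps\to0$, and if for all $k,j$, uniformly in $\mu$ and small $\eps$,
\begin{equation}\label{eq:regular}
|\partial^k\dot C^\eps_\mu(x)|\lesssim\mu^{\sigma-d-|k|-1}(1+|x|/\mu)^{-j}.
\end{equation}
A scale decomposition is regular if the family $G^\eps-G^\eps_\mu$ is.
\end{definition}

\begin{example}\label{ex:fourier}
Let $\chi\colon\R^d\to[0,1]$ be smooth and even, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For any scale decomposition and any $\lambda\in(0,\infty]$, the family
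\[
\hat C^\eps_\mu(\xi)=(1-\chi(\mu\xi))\big(\hat G^\eps(\xi)-\hat G^\eps_\lambda(\xi)\big)
\]
is regular. Indeed, by \eqref{eq:symbol}, the contribution of $G^\eps$ to $\partial_\mu\hat C^\eps_\mu$ is $\mu^{\sigma-1}$ times a function of $\mu\xi$ that stays in a bounded subset of $C_c^\infty$. Poisson summation gives \eqref{eq:regular} for this part. The contribution of $G_\lambda^\eps$ is $O(\mu^\infty)$ in $C^\infty$. The convergence requirements follow from the convergence of $G^\eps_\lambda$ and of each Fourier coefficient of $G^\eps$.
\end{example}

\subsection{Two estimates}

Fix an integer $r\ge1$. For $x\in\Lambda^\CV$, let $\varrho(x)$ be the diameter of the set of points $x_v$, and let $w_\mu=1+\varrho/\mu$. For test functions $f$ and translation-invariant distributions $U$ we define
\[
|f|_\mu=\max_{\mfn:\ |\mfn(v)|\le r\ \forall v}\ \sup\ \mu^{|\mfn|}\,|\partial^\mfn f|\,w_\mu^{-r},\qquad\|U\|_\mu=\sup_{|f|_\mu\le1}|U(f)| .
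\]
Note that $\|U\|_\mu\le\|U\|_s$ for $s\le\mu$.

\begin{lemma}\label{lem:edge}
Let $C_\mu$ be regular. There is a constant $M$, independent of the diagram $\Gamma$ and of its edge $e$, such that for every weight $u$,
\[
\|(\dot C_\mu)_e\,u(\Gamma\setminus e)\|_\mu\le M\mu^{\deg\Gamma-1}\prod_\gamma\mu^{-\deg\gamma}\|u(\gamma)\|_\mu .
\]
The product runs over the one or two components $\gamma$ of $\Gamma\setminus e$.
\end{lemma}

\begin{proof}
Let $e$ join $v$ and $v'$ with indices $\mfa,\mfb$, and put $\kappa_e=-[\mfa]-[\mfb]$. Only derivatives in $x_v$ and $x_{v'}$ can fall on $(\dot C_\mu)_e$. So for $|f|_\mu\le1$, Leibniz' rule and \eqref{eq:regular} give
\begin{equation}\label{eq:leibniz}
\mu^{|\mfn|}\big|\partial^\mfn\big((\dot C_\mu)_ef\big)\big|\lesssim\mu^{\kappa_e-1}(1+|x_v-x_{v'}|/\mu)^{-r-d-1}w_\mu^r,
\end{equation}
with a constant independent of $\Gamma$. If $\Gamma\setminus e$ is connected, its degree is $\deg\Gamma-\kappa_e$, and we are done.

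Otherwise there are two components, and $\deg\Gamma=\deg\gamma_1+\deg\gamma_2+\kappa_e+d$. By the Hahn--Banach and Riesz theorems,
\[
u(\gamma_i)(f)=\sum_\mfn\mu^{|\mfn|}\int\partial^\mfn f\;w_\mu^{-r}\dd m^i_\mfn
\]
for measures $m^i_\mfn$ whose total variations add up to at most $\|u(\gamma_i)\|_\mu$. After averaging, we may take them translation invariant. The one-point marginals of $|m^i_\mfn|$ are then multiples of Lebesgue measure. Now use \eqref{eq:leibniz} and
\[
w_\mu(x^1,x^2)\le w_\mu(x^1)\,(1+|x_v-x_{v'}|/\mu)\,w_\mu(x^2).
\]
What remains is the integral of $(1+|x_v-x_{v'}|/\mu)^{-d-1}$ over $\Lambda^2$, which is $O(\mu^d)$.
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $\omega=\lfloor-\deg\Gamma\rfloor$ satisfy $0\le\omega<r$, and let $s,\mu\in(0,1]$. With constants depending on $\Gamma$,
\[
\|\CT_\Gamma U\|_\mu\lesssim\sum_{j=0}^\omega(s/\mu)^j\|U\|_s,\qquad\text{and}\qquad\|U-\CT_\Gamma U\|_\mu\lesssim(s/\mu)^{\omega+1}\|U\|_s\quad\text{if }s\le\mu .
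\]
\end{lemma}

\begin{proof}
It suffices to treat one base point $v$ in \eqref{eq:T}. The first bound follows from $|X_v^\mfn|_s\lesssim s^{|\mfn|}$ and $\|\delta^\mfn\|_\mu\le\mu^{-|\mfn|}$.

For the second, take $|f|_\mu\le1$. By averaging, we may assume that $f$ is translation invariant. The quantity to bound is then $U(\tilde f)$, where
\[
\tilde f=f-\sum_{\mfn(v)=0,\ |\mfn|\le\omega}\delta^\mfn(f)\,X_v^\mfn/\mfn!\,.
\]
We have $|\tilde f|_\mu\lesssim1$, and the derivatives of $\tilde f$ of order at most $\omega$ vanish on the diagonal. Let $\partial^\mfm$ be a derivative of total order $j$ that enters the norm. Where $\varrho\ge\mu$, we have $w_\mu\le2(s/\mu)w_s$, so
\[
s^j|\partial^\mfm\tilde f|\lesssim(s/\mu)^rw_s^r .
\]
Where $\varrho\le\mu$, Taylor's formula gives
\[
s^j|\partial^\mfm\tilde f|\lesssim(s/\mu)^j(\varrho/\mu)^{(\omega+1-j)_+}\le(s/\mu)^{\omega+1}w_s^r .
\]
Thus $|\tilde f|_s\lesssim(s/\mu)^{\omega+1}$, as required.
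\end{proof}

\subsection{The induction}

Call a family of characters $g^\eps$ \emph{admissible} if $\CT_\Gamma(g^\eps\star G^\eps)(\Gamma)$ converges as $\eps\to0$ for every diagram $\Gamma$. The BPHZ character is admissible by \eqref{eq:bogo}.

\begin{proposition}\label{prop:induction}
Let $g^\eps$ be admissible, $C^\eps_\mu$ regular, and $u_\mu=g^\eps\star C^\eps_\mu$. Suppose that $r>-\deg\gamma$ for all connected subgraphs $\gamma$ of the diagram $\Gamma$. Then $u_\mu(\Gamma)$ converges for $\|\cdot\|_\mu$ as $\eps\to0$, and uniformly in $\mu\le1$ and small $\eps$,
\[
\|u_\mu(\Gamma)\|_\mu\lesssim\mu^{\deg\Gamma}(1+|\log\mu|)^{|\CE|}.
\]
\end{proposition}

\begin{proof}
We argue by induction on $|\CE|$, the case of no edge being trivial. By \eqref{eq:star}, Lemma~\ref{lem:edge} and the induction hypothesis, $\dot u_s(\Gamma)$ converges for $\|\cdot\|_s$ as $\eps\to0$, and
\[
\|\dot u_s(\Gamma)\|_s\lesssim s^{\deg\Gamma-1}(1+|\log s|)^{|\CE|-1}.
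\]
If $\deg\Gamma>0$, then $g^\eps(\Gamma)=0$ and $u_\mu(\Gamma)=\int_0^\mu\dot u_s(\Gamma)\dd s$, which gives the bound.

If $\deg\Gamma\le0$, then $(1-\CT_\Gamma)g^\eps(\Gamma)=0$, so
\[
u_\mu(\Gamma)=\CT_\Gamma u_1(\Gamma)-\int_\mu^1\CT_\Gamma\dot u_s(\Gamma)\dd s+\int_0^\mu(1-\CT_\Gamma)\dot u_s(\Gamma)\dd s .
\]
Lemma~\ref{lem:taylor} bounds both integrals as claimed. For the first we use $\deg\Gamma+j\le0$ for $j\le\omega$, and for the second $\deg\Gamma+\omega+1>0$. To handle the boundary term, we write $g^\eps\star G^\eps=u_1\star(G^\eps-C_1^\eps)$, which yields
\[
\CT_\Gamma u_1(\Gamma)=\CT_\Gamma(g^\eps\star G^\eps)(\Gamma)-\CT_\Gamma\sum_{\bar\Gamma\subsetneq\Gamma}u_1(\bar\Gamma)\prod_{e\notin\bar\Gamma}(G^\eps-C^\eps_1)_e .
\]
This converges by admissibility and the induction hypothesis. It is local of order $\omega$, so its norm is $O(\mu^{-\omega})=O(\mu^{\deg\Gamma})$.

In both cases, dominated convergence shows that $u_\mu(\Gamma)$ has a limit as $\eps\to0$.
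\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Apply the proposition to Example~\ref{ex:fourier} with $\lambda=\infty$. For every $\lambda>0$,
\[
\hat u_\lambda=u_1\star\big((G^\eps-C^\eps_1)-G^\eps_\lambda\big),
\]
and the kernel on the right converges in $C^\infty$. So $\hat u_\lambda$ converges, and its limit has the same form. By Lemma~\ref{lem:star}, the limit solves \eqref{eq:pol}. For a regular decomposition, the bound is the proposition applied to $C_\mu=G-G_\mu$.
\end{proof}

Only admissibility was used, so other schemes are covered too. Let $\mathcal S$ be a complement, in the space of real functions of $\eps$, of the functions that converge at $0$. Let $\mathrm{Sing}$ be the associated projection onto $\mathcal S$, and define $g_{\mathcal S}$ by \eqref{eq:bogo} with $\mathrm{Sing}\,\CT_\Gamma$ in place of $\CT_\Gamma$.

\begin{corollary}\label{cor:schemes}
Theorem~\ref{thm:limit} holds for $g_{\mathcal S}$. The resulting $V_0-\alpha V$ is the only series of local counterterms with coefficients in $\mathcal S$ for which the solution of \eqref{eq:pol} converges as $\eps\to0$.
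\end{corollary}

\begin{proof}
The family $g_{\mathcal S}$ is admissible by construction. Given two such series of counterterms, consider the first $(n,L)$ in the lexicographic order at which they differ. At this order the difference of the two solutions does not depend on $\lambda$. For each $\phi$ it both converges and belongs to $\mathcal S$, so it vanishes, a contradiction.
\end{proof}

This is the prescription that defines the counterterms in \cite[Chapter 2]{Costello}. On a flat torus they therefore come from a Connes--Kreimer character, which addresses the question of Costello recalled in \cite{BLM}.

\section{Large orders}

This section proves Theorem~\ref{thm:lipatov}. We set $\hbar=1$ and $\nu=p/2-1$, and fix $\lambda$ and the field $\phi$. Let $u_\mu$ be the limit as $\eps\to0$ of $\gB\star C^\eps_\mu$, with the family of Example~\ref{ex:fourier}. Constants denoted by $K$ may change from line to line. They do not depend on $\mu$ until $\mu$ is fixed in Section~\ref{sec:saddle}.

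\subsection{Bounds valid for all diagrams}

Let $\delta>0$ be the smallest difference between the two sides of \eqref{eq:subcrit}, and let $\kappa=\delta/(2p+2)$. We only need the diagrams in which the indices at each vertex form part of a monomial of $F$, since $\Upsilon[\Gamma]=0$ otherwise. This class is stable under taking connected subgraphs, and its members satisfy
\[
\deg\Gamma\ge\delta|\CV|-d,\qquad|\CE|\le p|\CV|/2 .
\]
We may therefore take $r=d+1$ for all of them.

\begin{proposition}\label{prop:exp}
For all these diagrams and all $\mu\le1$, we have $\|u_\mu(\Gamma)\|_\mu\le K^{|\CV|}\mu^{\deg\Gamma-\kappa|\CV|}$.
\end{proposition}

\begin{proof}
Choose $n_0$ such that $\deg\Gamma-\kappa|\CV|\ge\delta|\CV|/2$ whenever $|\CV|>n_0$. Finitely many diagrams have $|\CV|\le n_0$, and Proposition~\ref{prop:induction} gives the bound for them with some constant $K_0$. Let $K_1=\max(1,pM/\delta)$. We prove the bound with the prefactor $K_0^{|\CV|}K_1^{|\CE|}$ by induction on $|\CE|$, uniformly in small $\eps$.

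If $|\CV|>n_0$, there is no counterterm for $\Gamma$, and Lemma~\ref{lem:edge} gives
\[
\|u_\mu(\Gamma)\|_\mu\le|\CE|\,M\,K_0^{|\CV|}K_1^{|\CE|-1}\int_0^\mu s^{\deg\Gamma-\kappa|\CV|-1}\dd s .
\]
The integration compensates the number of edges, because $|\CE|M/(\deg\Gamma-\kappa|\CV|)\le pM/\delta\le K_1$. This closes the induction.
\end{proof}

\begin{lemma}\label{lem:trees}
The character $\gB$ vanishes on every tree with at least one edge.
\end{lemma}

\begin{proof}
The degree of a tree is the sum over its edges of $\sigma-|\mfa|-|\mfb|$, and each term is non-negative because $2q\le\sigma$. So only trees of degree $0$ matter. For such a tree, \eqref{eq:bogo} gives inductively $\gB(\Gamma)=-\delta^0\prod_e\int_\Lambda G_e$. Each $G_e$ is a derivative of order $\sigma>0$, so its integral vanishes.
\end{proof}

\subsection{Reduction to finitely many modes}

Split $C=C^<+C^>$, where $\hat C^<(\xi)=\chi(\mu\xi)\hat C(\xi)$. Both kernels are positive semidefinite. Denote their Cameron--Martin spaces by $H^<$ and $H^>$. The first has finite dimension $N_\mu$. The letters $\psi$ and $\zeta$ always denote elements of $H^<$ and $H^>$, and $|\psi|$, $|\zeta|$ their norms there. The map
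\[
\pi\colon H^<\oplus H^>\to H,\qquad\pi(\psi,\zeta)=\psi+\zeta,
\]
restricts to an isometry from $(\ker\pi)^\perp$ onto $H$. Since $\hat C(\xi)\lesssim(1+|\xi|)^{-\sigma}$, the three spaces embed into the Sobolev space $H^{\sigma/2}$, uniformly in $\mu$.

Write $V^{u_\mu}=\sum_j\alpha^jV^>_j$ and $\exp V_\lambda[\phi]=\sum_nZ_n\alpha^n$. We have $\hat u_\lambda=u_\mu\star C^<$. By Lemma~\ref{lem:star}, $\exp V_\lambda[\phi]$ is thus the average of $\exp V^{u_\mu}[\phi+\cdot\,]$ under the standard Gaussian measure on $H^<$. Define the polynomial
\[
\CW_n(a,\psi)=\sum_{j\le n}(an^{-\nu})^j\,V_j^>[\phi+\sqrt n\,\psi].
\]
Writing $[a^j]$ for the coefficient of $a^j$, we obtain for $0\le k\le n$ the exact formula
\begin{equation}\label{eq:exact}
Z_{n-k}=n^{\nu(n-k)}\Big(\frac n{2\pi}\Big)^{N_\mu/2}\int_{H^<}\big([a^{n-k}]e^{\CW_n(a,\psi)}\big)\,e^{-n|\psi|^2/2}\dd\psi .
\end{equation}

\begin{lemma}\label{lem:compact}
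The symmetric $p$-linear form $T$ of $Q$ is bounded and sequentially weakly continuous on $H^{\sigma/2}$. In particular instantons exist, and there is $\eta(\mu)$, tending to $0$ with $\mu$, such that
\[
|T(\zeta,h_2,\dots,h_p)|\le\eta(\mu)\,|\zeta|\prod_i\|h_i\|_{H^{\sigma/2}} .
\]
\end{lemma}

\begin{proof}
The map $h\mapsto h_\mfa$ sends $H^{\sigma/2}$ to $H^{d/2-[\mfa]}$, and $[\mfa]\le d/2$. If $[\mfa]=d/2$, it is bounded into $L^2$. Otherwise it is compact into $L^t$ whenever $1/t>[\mfa]_+/d$. By \eqref{eq:subcrit}, each monomial has at most one factor of the first kind, and the exponents can be chosen so that H\"older's inequality applies. This gives boundedness and weak continuity.

Elements of $H^>$ have no frequency below $1/\mu$, so unit vectors of $H^>$ tend weakly to $0$ as $\mu\to0$. If $\eta(\mu)$ did not tend to $0$, weakly convergent subsequences of the $h_i$ would contradict weak continuity.
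\end{proof}

Let $\langle\psi\rangle=\max(1,|\psi|)$, and let $\nabla_>$ be the gradient in $H^>$. We extend $Q$ and the inner product $\zeta\cdot\zeta$ holomorphically to the complexified spaces.

\begin{lemma}\label{lem:expansion}
Let $B\ge1$. If $\mu$ is small enough, the following holds on the set of complex $(a,\psi)$ with $|a|\langle\psi\rangle^p<B$.
\begin{enumerate}
\item[(a)] The equation $\zeta=a\nabla_>Q[\psi+\zeta]$ has a unique solution with $|\zeta|\le1$. The function
\[
W(a,\psi)=aQ[\psi+\zeta]-\tfrac12\zeta\cdot\zeta
\]
is holomorphic and satisfies $\partial_aW=Q[\psi+\zeta]$ and $|W-aQ[\psi]|\le KB\eta(\mu)$.
\item[(b)] Uniformly on this set, $\CW_n=nW+O(\sqrt n)$.
\item[(c)] If $\phi=0$ and $F$ has no monomial of degree $p-1$, then $\CW_n=nW+\tilde W+O(n^{-1/2})$, for a holomorphic function $\tilde W$ that is real at real points.
\end{enumerate}
The constants in the error terms depend on $\mu$.
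\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compact}, the map $\zeta\mapsto a\nabla_>Q[\psi+\zeta]$ and its derivative are bounded by $KB\eta(\mu)$ on the unit ball. For small $\mu$ it is a contraction, and its fixed point is holomorphic in $(a,\psi)$. This fixed point is a critical point in $\zeta$ of the expression that defines $W$. Claim (a) follows.

For $\theta\in\C$ with $|\theta|\le1$, consider the polynomial $F_\theta(y)=\theta^pF(y/\theta)$. Let $\Upsilon^\theta$ be its elementary differentials, evaluated at the field $\psi+\theta\phi$. Set
\[
U_{j,L}(\theta,\psi)=\sum_{|\CV|=j,\ L(\Gamma)=L}\frac{u_\mu(\Gamma)(\Upsilon^\theta[\Gamma])}{S(\Gamma)} .
\]
For $\theta=n^{-1/2}$ we have $\Upsilon[\Gamma][\phi+\sqrt n\psi]=n^{pj/2-|\CE|}\,\Upsilon^\theta[\Gamma]$. Since $pj/2-|\CE|-\nu j=1-L$, this gives
\begin{equation}\label{eq:loops}
\CW_n(a,\psi)=\sum_{j\le n}\sum_La^j\,n^{1-L}\,U_{j,L}(n^{-1/2},\psi).
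\end{equation}

We now bound $U_{j,L}$. The frequencies of $\psi$ are at most $2/\mu$, so the Cauchy--Schwarz inequality in Fourier space gives, for $|l|\le r$,
\[
\mu^{|l|}\|\partial^l(\psi+\theta\phi)_\mfb\|_\infty\le K\mu^{-[\mfb]_+-\kappa}\langle\psi\rangle .
\]
At a vertex $v$, the indices of the half-edges together with those of any monomial of $\Upsilon_v^\theta$ form a monomial of $F$. Therefore \eqref{eq:subcrit} yields
\[
\mu^{d-\kappa-\sum_{h\text{ at }v}[\mfa(h)]}\;|\Upsilon^\theta_v|_\mu\le K\mu^{\delta-(p+1)\kappa}\langle\psi\rangle^p=K\mu^{\delta/2}\langle\psi\rangle^p .
\]
Multiplying over the vertices and using Proposition~\ref{prop:exp}, we find that each diagram is bounded by $\mu^{-d}(K\mu^{\delta/2}\langle\psi\rangle^p)^j$. By the count in \eqref{eq:labelled}, the sum of $1/S(\Gamma)$ over diagrams with $j$ vertices and $E\le pj/2$ edges is at most $(Kj)^{2E}/(j!\,E!)\le K^jj^{E-j}$. Hence, for $\mu$ small in terms of $B$,
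\begin{equation}\label{eq:Ubound}
|a^jU_{j,L}(\theta,\psi)|\le\mu^{-d}(KB\mu^{\delta/2})^j\,j^{L-1}\le\mu^{-d}\,2^{-j}j^{L-1}.
\end{equation}

For $j\le n$ there are at most $pj$ values $L\ge2$, and each satisfies $(j/n)^{L-1}\le j/n$. The terms with $L\ge2$ in \eqref{eq:loops} therefore add up to $O(1/n)$. For $L=0,1$, the series $W_L(a,\theta,\psi)=\sum_{j\ge1}a^jU_{j,L}$ are bounded holomorphic functions with exponentially small tails. Thus
\[
\CW_n=nW_0(a,n^{-1/2},\psi)+W_1(a,n^{-1/2},\psi)+O(1/n).
\]

By Lemma~\ref{lem:trees}, $W_0(a,0,\psi)$ is the sum of the bare trees with vertices $aQ$ and propagator $C^>$. Iterating the equation in (a), where $\nabla_>Q=C^>\rD Q$, expands $a\partial_aW=aQ[\psi+\zeta]$ into the same trees with one marked vertex. So $W_0(a,0,\psi)$ and $W(a,\psi)$ have the same Taylor series in $a$, and they coincide. Cauchy's estimates in $\theta$ now give (b).

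Under the assumptions of (c), we have $F_\theta=F_0+O(\theta^2)$, so $\partial_\theta W_0$ vanishes at $\theta=0$. We take $\tilde W=(\frac12\partial_\theta^2W_0+W_1)|_{\theta=0}$.
\end{proof}

\subsection{The saddle point}\label{sec:saddle}

Let $\Phi_\star=1+\max I=\log A-\nu$. Choose $R_0>\sqrt p$ and $0<c_0<\min(1,A/2)$ such that
\begin{equation}\label{eq:choice}
\log c_0+2\le\Phi_\star-1,\qquad p\log t+A+1-\frac{t^2}2\le\Phi_\star-1-\frac{t^2}4\quad\text{for }t\ge R_0 .
\end{equation}
These constants do not depend on $\mu$. Set $B=3R_0^p/c_0$, and fix $\mu$ small enough in terms of $R_0$, $c_0$ and $A$ for Lemma~\ref{lem:expansion} and the arguments below. The relevant fields lie in the compact set
\[
\CU=\{\psi\in H^<:\ |\psi|\le R_0,\ |Q[\psi]|\ge c_0\}.
\]

\begin{lemma}\label{lem:outside}
For large $n$ and $0\le k\le n$, the complement of $\CU$ contributes at most $Kc_0^{-k}e^{n(\Phi_\star-1)}$ to the integral in \eqref{eq:exact}.
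\end{lemma}

\begin{proof}
If $|\psi|\ge R_0$, use Cauchy's inequality on the circle $|a|=|\psi|^{-p}$. There $|aQ[\psi]|\le A$, so $|\CW_n|\le n(A+1)$ by Lemma~\ref{lem:expansion}. The coefficient is then at most $|\psi|^{pn}e^{n(A+1)}$.

If $|\psi|\le R_0$ and $|Q[\psi]|<c_0$, use the circle $|a|=1/c_0$, on which $|\CW_n|\le2n$. The coefficient is at most $c_0^{n-k}e^{2n}$. In both cases we conclude with \eqref{eq:choice}.
\end{proof}

For $\psi\in\CU$ and $|t|<3$, write
\[
\CW_n(t/Q[\psi],\psi)=n\big(t+h_n(t)\big),\qquad W(t/Q[\psi],\psi)=t+h(t).
\]
By Lemma~\ref{lem:expansion}, $h_n=h+O(n^{-1/2})$, and $h$ is uniformly as small as we wish when $\mu$ is small. By Cauchy's estimates, the same holds for the first three derivatives on $|t|\le2$. These functions are real on the real axis. Hence
\[
f_n(t)=t+h_n(t)-\log t
\]
has a unique real critical point $t_n$ near $1$, and $\beta_n=t_n^2f_n''(t_n)$ is close to $1$. Define $f$, $t_\infty$ and $\beta$ in the same way from $h$, and put
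\[
\Phi(\psi)=\log|Q[\psi]|+f(t_\infty)-\tfrac12|\psi|^2 .
\]
By the implicit function theorem, $\Phi$ and $\beta$ are real analytic near $\CU$.

\begin{lemma}\label{lem:saddle}
Uniformly in $\psi\in\CU$ and $0\le k\le n$, as $n\to\infty$,
\[
[a^n]e^{\CW_n}=\frac{Q[\psi]^n\,e^{nf_n(t_n)}}{\sqrt{2\pi n\beta_n}}\,(1+o(1)),\qquad\big|[a^{n-k}]e^{\CW_n}\big|\le K(2/c_0)^k\,\big|[a^n]e^{\CW_n}\big| .
\]
\end{lemma}

\begin{proof}
With $t=t_ne^{i\vartheta}$, Cauchy's formula reads
\[
[a^{n-k}]e^{\CW_n}=\frac{Q[\psi]^{n-k}}{2\pi}\int_{-\pi}^\pi t^k\,e^{nf_n(t)}\dd\vartheta .
\]
The function $\vartheta\mapsto\mathrm{Re}\,h_n(t)$ is even and has a small second derivative. Also $\mathrm{Re}\,t-t_n=-t_n(1-\cos\vartheta)$. Therefore $\mathrm{Re}f_n(t)\le f_n(t_n)-\vartheta^2/10$ on $[-\pi,\pi]$. Moreover $f_n(t)=f_n(t_n)-\beta_n\vartheta^2/2+O(|\vartheta|^3)$. Substituting $\vartheta=y/\sqrt n$ gives the first claim. Taking absolute values under the integral, and using $t_n/|Q[\psi]|\le2/c_0$, gives the second.
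\end{proof}

The next lemma identifies the phase. It shows that its maximum does not depend on $\mu$.

\begin{lemma}\label{lem:phase}
The maximum of $\Phi$ on $\CU$ is $\Phi_\star$, and it is attained only in the interior. Under the assumption of Theorem~\ref{thm:lipatov}(iii), the maximisers form a compact manifold of dimension $z$, and the Hessian of $\Phi$ there has nullity $z$.
\end{lemma}

\begin{proof}
On $H^<\oplus H^>$ consider
\[
J(\psi,\zeta)=\log|Q[\psi+\zeta]|-\tfrac12|\psi|^2-\tfrac12|\zeta|^2 .
\]
This function is $I\circ\pi$ minus half the squared norm of the component in $\ker\pi$. So $\max J=\max I$, and the maximisers of $J$ are the lifts of the instantons to $(\ker\pi)^\perp$.

Let $\psi\in\CU$ and $a=t_\infty/Q[\psi]$, and let $\zeta(\psi)$ be the solution given by Lemma~\ref{lem:expansion}(a). The equation $f'(t_\infty)=0$ says that $a\partial_aW=1$, that is, $aQ[\psi+\zeta(\psi)]=1$. It follows that $\zeta(\psi)$ is a critical point of $J(\psi,\cdot)$, and that
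\begin{equation}\label{eq:PhiJ}
\Phi(\psi)=W(a,\psi)-\log|a|-\tfrac12|\psi|^2=1+J(\psi,\zeta(\psi)).
\end{equation}
By Lemma~\ref{lem:compact}, the Hessian of $J(\psi,\cdot)$ on the unit ball is $-\mathrm{Id}+O(\eta(\mu))$. Hence $\zeta(\psi)$ is the only critical point in this ball.

Now let $(\psi,\zeta)$ maximise $J$. Then $|\psi|^2+|\zeta|^2=p$ and $|Q[\psi+\zeta]|=A$. Furthermore $\zeta=\nabla_>Q[\psi+\zeta]/Q[\psi+\zeta]=O(\eta(\mu))$. For small $\mu$ we deduce that $|Q[\psi]|>A/2$. So $\psi$ is interior to $\CU$, and $\zeta=\zeta(\psi)$. Together with \eqref{eq:PhiJ}, this shows that $\max\Phi=\Phi_\star$, and that $\psi\mapsto(\psi,\zeta(\psi))$ maps the maximisers of $\Phi$ onto those of $J$.

Under the assumption of (iii), the maximisers of $J$ form a manifold of dimension $z$ on which the Hessian of $J$ has nullity $z$. This manifold lies in the graph of the smooth map $\zeta(\cdot)$, so it projects diffeomorphically onto the compact set of maximisers of $\Phi$. By \eqref{eq:PhiJ}, the Hessian of $\Phi$ is the Schur complement of the invertible block $\rD_\zeta^2J$ in the Hessian of $J$. It has the same nullity.
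\end{proof}

\subsection{Conclusion of the proof}

It remains to pass from $\exp V_\lambda$ to $V_\lambda$. The following is a variant of a theorem of Bender \cite{Bender}.

\begin{lemma}\label{lem:log}
Let $\nu>0$, $Z=1+\sum_{n\ge1}Z_n\alpha^n$ and $Y_n=A^n(n!)^\nu e^{o(n)}$. Assume that $|Z_{n-k}|\le K(Kn^{-\nu})^kY_n$ for large $n$ and $0\le k\le n$. Then $[\alpha^n]\log Z=Z_n+o(Y_n)$.
\end{lemma}

\begin{proof}
Rescale so that $A=1$. Choose $\varsigma\in(0,1/2)$ with $Ke\varsigma^\nu\le1/2$, and then $\tau\in(0,1)$ with $\tau<\nu\varsigma\log2$. Let $Z_{\le l}$ be the truncation of $Z$ at order $l$, and let $\rho_l=e^{-\tau}(l!)^{-\nu/l}$. For $j\le l$ we have $|Z_j|\rho_l^j\le|Z_j|(j!)^{-\nu}e^{-\tau j}$, which is summable in $j$. By dominated convergence, $|Z_{\le l}-1|\le1/2$ on the disc of radius $\rho_l$ for large $l$. Cauchy's inequality then bounds the coefficients $\tilde Z_k$ of $1/Z$ by $K_\tau e^{\tau k}(k!)^\nu$.

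With $l=\lfloor n/2\rfloor$, we have $\log Z=\log Z_{\le l}+(Z-Z_{\le l})/Z_{\le l}+O(\alpha^{n+1})$. Hence
\[
[\alpha^n]\log Z=Z_n+[\alpha^n]\log Z_{\le l}+\sum_{1\le k<n-l}Z_{n-k}\tilde Z_k .
\]
The second term is at most $\rho_l^{-n}=(n!)^\nu2^{-\nu n}e^{\tau n+o(n)}$, which is $o(Y_n)$. In the sum, a term with $k\le\varsigma n$ is at most $KK_\tau Y_n\big(Ke(k/n)^\nu\big)^k$. These terms add up to $o(Y_n)$ by dominated convergence. A term with $\varsigma n<k\le n/2$ is at most
\[
(n!)^\nu\binom nk^{-\nu}e^{\tau n+o(n)}\le(n!)^\nu\,2^{-\nu\varsigma n}e^{\tau n+o(n)},
\]
which is exponentially small compared with $Y_n$.
\end{proof}

We also use a consequence of the resolution of singularities, see \cite[Theorem 2.10]{Lin}. Let $\Omega$ be a compact set defined by finitely many real analytic inequalities. Let $f\ge0$ be analytic near $\Omega$, with a zero in $\Omega$ and nowhere locally constant, and let $\rho$ be smooth and positive. Then $\int_\Omega e^{-nf}\rho$ has an asymptotic expansion in terms $n^{-\gamma}(\log n)^m$, with $\gamma$ positive rational and $m\in\N$.

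\begin{proof}[Proof of Theorem~\ref{thm:lipatov}]
Define the positive sequence
\[
Y_n=n^{\nu n}\Big(\frac n{2\pi}\Big)^{N_\mu/2}\int_\CU\frac{|Q[\psi]|^n\,e^{nf_n(t_n)-n|\psi|^2/2}}{\sqrt{2\pi n\beta_n}}\dd\psi .
\]
We have $f_n(t_n)=f(t_\infty)+O(n^{-1/2})$. By Lemma~\ref{lem:phase}, the integral $\int_\CU e^{n(\Phi-\Phi_\star)}$ is bounded above by a constant and below by a negative power of $n$. Since $e^{\Phi_\star}=Ae^{-\nu}$, Stirling's formula gives
\[
Y_n=n^{\nu n}e^{n\Phi_\star+O(\sqrt n)}=A^n(n!)^\nu e^{O(\sqrt n)} .
\]
The contribution in Lemma~\ref{lem:outside} is exponentially smaller. Formula \eqref{eq:exact} and Lemma~\ref{lem:saddle} therefore give $|Z_{n-k}|\le K(Kn^{-\nu})^kY_n$ for all large $n$. They also give $Z_n\sim Y_n$ when $Q[\psi]^n$ is positive on $\CU$, which is the case if $n$ is even or $Q\ge0$. By Lemma~\ref{lem:log}, $V^{(n)}[\phi]=Z_n+o(Y_n)$. This proves (i), and shows that $V^{(n)}[\phi]\sim Y_n$ for the values of $n$ in the statement.

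Under the assumption of (ii), take $\phi=0$. Lemma~\ref{lem:expansion}(c) and first-order perturbation of the critical value give, uniformly on $\CU$,
\[
nf_n(t_n)=nf(t_\infty)+\tilde W\big(t_\infty/Q[\psi],\psi\big)+o(1),\qquad\beta_n=\beta+o(1).
\]
Consequently there is a positive analytic function $\rho$ such that
\[
Y_n\sim A^n(n!)^\nu\,n^{(N_\mu-1-\nu)/2}\int_\CU e^{-n(\Phi_\star-\Phi)}\rho\dd\psi .
\]
We apply the expansion quoted above near the zeros of $\Phi_\star-\Phi$. This function is not locally constant there, since it is analytic and positive on the boundary of $\CU$. The integral is bounded below by a power of $n$, so its expansion has a first non-zero term, and this term is positive. This proves (ii).

Under the assumption of (iii), Lemma~\ref{lem:phase} and the classical Laplace method show that the integral is equivalent to a positive multiple of $n^{-(N_\mu-z)/2}$. Hence $m=0$ and $b=(z-1-\nu)/2=z/2-p/4$.
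\end{proof}

\end{document}
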